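# Optimal convergence rates for the Oliker–Prussner method without smoothness or ellipticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Oliker–Prussner discretization of the Monge–Ampère equation satisfies the same kind of maximum-norm estimate as linear finite elements for the Laplacian. The error is $O(h|\log h|)$ for every Lipschitz Alexandrov solution, and $O(h^{1+\alpha}|\log h|)$ for every $C^{1,\alpha}$ solution, $0<\alpha\le1$. This holds in every dimension and on every simplicial mesh. The right-hand side may be discontinuous, degenerate or a singular measure. The exponents are optimal, and the logarithm cannot be removed in general. We also obtain a rate for all continuous solutions of finite mass, and improved $W^2_p$ rates. The main tool is a second-order stability theorem for Brenier potentials, with absolute constants. It also shows that entropic potentials converge uniformly at rate $\varepsilon|\log\varepsilon|^2$ for arbitrary compactly supported targets.

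## 1. Introduction

### 1.1 The scheme

Let $\Omega\subset\mathbb R^d$ be a bounded open convex set of diameter $D$. Let $u\in C(\overline\Omega)$ be a convex Alexandrov solution of
$$\det D^2u=\mu ,$$
where $\mu$ is a finite measure. This means that $\mathrm{MA}(u)(E):=|\partial u(E)|=\mu(E)$ for all Borel sets $E\subset\Omega$.

Let $\Omega_h\subset\overline\Omega$ be a closed convex polytope with a conforming simplicial mesh, whose boundary nodes lie on $\partial\Omega$. Write $x_i$ for the nodes and $\lambda_i$ for the hat functions. Let $h_T$ be the diameter of a simplex $T$, and let $h=\max h_T$.

The *cell* of a nodal function $v$ at $x_i$ is
$$\partial v(x_i)=\{y:\ v(x_j)\ge v(x_i)+y\cdot(x_j-x_i)\ \text{for all }j\}.$$
We call $v$ convex if all its cells are nonempty, and then identify it with its convex envelope on $\Omega_h$. The Oliker–Prussner solution [OP], in the form studied in [NoZ, NeZ], is the unique convex nodal function $u_h$ such that
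$$|\partial u_h(x_i)|=f_i:=\int\lambda_i\,d\mu\ \text{ at interior nodes},\qquad u_h=u\ \text{ at boundary nodes}.\tag{1}$$
Thus $\mathrm{MA}(u_h)=\sum f_i\delta_{x_i}$ in the interior of $\Omega_h$.

### 1.2 Previous results

The scheme is designed for weak solutions, but its error analysis has required much more.

- Nochetto and Zhang [NoZ] assume that the interior nodes form a lattice and that $0<\lambda I\le D^2u\le\Lambda I$. They obtain the maximum-norm rate $h^{k+\alpha-2}$ for $u\in C^{k,\alpha}(\overline\Omega)$ with $2<k+\alpha\le4$ (see also [NeZ, §3]). Second order therefore requires $C^{3,1}$. For piecewise smooth $C^{1,1}$ solutions whose Hessian jumps across a hypersurface, their rate is $h^{1/d}$.
- Chen, Huang and Wang [CHW] obtain a similar hierarchy of rates on grids, for positive continuous densities. Jin, Li, Tran and Tu [JLTT] prove the rates $h^{k+\alpha-2}$ for general periodic approximations of a positive density. These rates are optimal in their setting, where the density is sampled rather than integrated.
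- Neilan and Zhang [NeZ] treat uniformly convex $C^{3,1}$ solutions on lattices. They prove the discrete $W^2_p$ rate $h^{1/p}$ for $p>d$ and $(h|\log h|)^{1/d}$ for $p\le d$. They also observe convergence rates for nonsmooth solutions that their theory does not cover.

Without regularity, the strongest available tool is the stability theory of optimal transport, developed in [Be, DM] and recently made sharp in [OAI, LM]. Let $\rho$ be the uniform probability measure on a convex body $K$, and let $\phi,\psi$ be convex Lipschitz functions with the same mean. Then [LM, Theorem 1.4] gives
$$\|\phi-\psi\|_{L^2(\rho)}\le 2\operatorname{diam}(K)\,W_2(\nabla\phi_\#\rho,\nabla\psi_\#\rho).\tag{2}$$
This estimate is of first order. In the maximum norm, interpolation with the Lipschitz bound yields only $h^{2/(d+2)}$.

### 1.3 New results

Put
$$\eta_h(u)=\max_T\ h_T\inf_{p\in\mathbb R^d}\|\nabla u-p\|_{L^\infty(T)}.$$

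**Theorem 1.** *There is an absolute constant $C$ such that, if $u$ is $L$-Lipschitz, $\eta>0$ and $\eta\ge\eta_h(u)$, then*
$$\|u-u_h\|_{L^\infty(\Omega_h)}\le C\,d\,\eta\,\log\Big(2+\frac{LD}{\eta}\Big).$$
*In particular, the error is $O(h|\log h|)$. It is $O(h^{1+\alpha}|\log h|)$ if $u\in C^{1,\alpha}(\overline\Omega)$ with $0<\alpha\le1$.*

No further assumption is made on $\mu$, on $\Omega$ or on the mesh. The estimate has the form of the classical one for the Laplacian [Sc]. Up to the logarithm, it gives first and second order with two derivatives fewer than [NoZ].

Section 5.3 shows that the exponents are optimal. It also shows that the logarithm is needed, even for $u=|x|^2/2$. The singular solution in [NeZ, Example III] belongs to $C^{1,1/3}$, so Theorem 1 proves the rate $4/3$ observed there, up to the logarithm.

Solutions that are not Lipschitz are also covered.

**Corollary 2.** *Let $\varpi$ be the modulus of continuity of $u$, and let $S_h=\{x\in\Omega:\operatorname{dist}(x,\partial\Omega)<h\}$. Then*
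$$\|u-u_h\|_{L^\infty(\Omega_h)}\le Cd\,\varpi(h)\log(2+D/h)+C_d\big(D^{d-1}h\,\mu(S_h)\big)^{1/d}.$$

We next consider second differences. Let $N_hu$ be the restriction of $u$ to the nodes, and put
$$\mathcal E_h=\sum_{x_i\text{ interior}}\big|f_i-|\partial N_hu(x_i)|\big|,\qquad 
\delta_ev(x)=\frac{v(x+he)-2v(x)+v(x-he)}{h^2|e|^2}.$$
Let $\mathcal N_e$ be the set of interior nodes $x_i$ for which $x_i\pm he$ are nodes.

**Theorem 3.** *Let $u\in C^{1,1}(\overline\Omega)$ and $h\le\frac12$. Suppose that $|e|\ge c>0$ and that $f_i\ge ch^d$ at all interior nodes. Then, for $1\le p<\infty$,*
$$\Big(h^d\sum_{x_i\in\mathcal N_e}|\delta_e(u-u_h)(x_i)|^p\Big)^{1/p}\le C(\mathcal E_h+h^2)^{1/p}|\log h|,$$
*where $C$ depends only on $c,d,p,D$ and $\|u\|_{C^{1,1}}$.*

In the lattice setting of [NeZ], their Lemma 3.1 gives $\mathcal E_h\le Ch^\alpha$ for uniformly convex $u\in C^{2,\alpha}(\overline\Omega)$, $0<\alpha\le1$. Hence the rate is $h^{1/p}|\log h|$ for every $p\ge1$, already for $C^{2,1}$ solutions. This improves the exponent $1/d$ for all $p<d$.

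Our last result concerns entropic optimal transport. Let $\rho$ be uniform on a convex body $K$, and let $\nu$ be any probability measure on a compact convex set $\mathcal X$. Let $\phi_0$ be the Brenier potential from $\rho$ to $\nu$. The entropic potentials solve
$$\phi_\varepsilon(y)=\varepsilon\log\int e^{(x\cdot y-v_\varepsilon(x))/\varepsilon}d\nu(x),\qquad 
v_\varepsilon(x)=\varepsilon\log\int e^{(x\cdot y-\phi_\varepsilon(y))/\varepsilon}d\rho(y).$$
Normalize $\phi_\varepsilon$ and $\phi_0$ to have mean zero.

**Theorem 4.** *For $0<\varepsilon\le\frac12$,*
$$\|\phi_\varepsilon-\phi_0\|_{L^\infty(K)}\le C\varepsilon|\log\varepsilon|^2,$$
*where $C$ depends only on $d$ and $\operatorname{diam}K\cdot\operatorname{diam}\mathcal X$.*

The power of $\varepsilon$ is optimal, as a symmetric two-point target shows. López-Rivera [LR] proved the locally uniform rate $\varepsilon^{1/(d+4)}$ under curvature assumptions on the marginals. See [GMS, GN] for further recent work on regularized potentials.

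### 1.4 Method

Since hat functions reproduce affine functions, the weights in (1) spread each unit of mass without moving its barycenter. We show that any perturbation of this kind changes the solution only to second order. Pointwise consistency is not used in the proof of Theorem 1.

The first ingredient is a duality argument in the spirit of Aubin and Nitsche. Elliptic regularity for the dual problem is replaced by a contact-set estimate that does not depend on ellipticity. This step builds on the Alexandrov–Bakelman–Pucci method [CC] and on the use of contact sets in [NeZ, §4]. The linearized equation is also the starting point of [LM].

The second ingredient is a nonlinear good-$\lambda$ argument, suggested by partial balayage. We carry out only as much of the perturbation as the comparison principle requires.

## 2. Second-order stability of Brenier potentials

In Sections 2–4, $K$ is a convex body and $\rho$ is its uniform probability measure. We write $\|\cdot\|_p$ for the norm of $L^p(\rho)$. For a function $\psi$ on $K$, put $\psi^*(x)=\max_{y\in K}(x\cdot y-\psi(y))$.

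Fix a compact convex set $\mathcal X$ and a convex Lipschitz function $\phi$ on $K$ such that $X(y):=\nabla\phi(y)\in\mathcal X$ almost everywhere. Put $M=\operatorname{diam}K\cdot\operatorname{diam}\mathcal X$. The *Fenchel gap* is
$$R(y,x)=\phi^*(x)+\phi(y)-x\cdot y.$$
It is convex in $x$, and $0\le R(y,x)\le\operatorname{diam}(K)\,|x-X(y)|$.

A *kernel* is a Borel family $P=(P_y)_{y\in K}$ of probability measures on $\mathcal X$. Its target is $\nu_P=\int P_y\,d\rho(y)$. By Brenier's theorem [Br], there is a unique convex Lipschitz function $\psi_P$ on $K$ with the same mean as $\phi$ and with $(\nabla\psi_P)_\#\rho=\nu_P$. By uniqueness and compactness, weak convergence of the targets implies uniform convergence of the potentials.

Write $\operatorname{bar}Q$ for the barycenter of a probability measure $Q$, and fix $\eta>0$.

**Definition.** A kernel $P$ is *$\eta$-admissible* if, for almost every $y$, we have $\operatorname{bar}P_y=X(y)$ and
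$$R(y,\operatorname{bar}Q)\le t\eta\tag{3}$$
whenever $0\le t<1$ and $Q$ is a probability measure with $(1-t)Q\le P_y$.

Taking for $Q$ the normalized restrictions of $P_y$ to small balls shows that
$$R(y,\cdot)\le\eta\quad\text{on }\operatorname{supp}P_y.\tag{4}$$

**Theorem 5.** *There is an absolute constant $C$ such that every $\eta$-admissible kernel satisfies*
$$\int\exp\Big(\frac{|\phi-\psi_P|}{C\eta}\Big)d\rho\le2,\qquad 
\|\phi-\psi_P\|_{L^\infty(K)}\le Cd\,\eta\log\Big(2+\frac M\eta\Big).$$

For a kernel $P$ with potential $\psi$ and target $\nu$, we use the notation
$$\omega=\phi-\psi,\qquad w=\psi^*-\phi^*,$$
$$r(y)=\int R(y,x)\,dP_y(x),\qquad r'(y)=R(y,\nabla\psi(y)),\qquad m=m(P)=\frac1\eta\int r\,d\rho .$$
For admissible kernels, $r\le\eta$ and $m\le1$. Double integrals are taken against $dP_y(x)\,d\rho(y)$.

The Fenchel inequality for $\psi$ and its equality case give
$$w(x)\ge\omega(y)-R(y,x),\qquad w(\nabla\psi(y))=\omega(y)-r'(y)\le\omega(y).\tag{5}$$
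If $P$ is admissible, Jensen's inequality for $\psi^*$ gives $w(X(y))\le\int w\,dP_y+r(y)$. Combining this with (5),
$$\omega(y)\le w(X(y))\le\int w\,dP_y+\eta.\tag{6}$$

We need three elementary lemmas. The first allows us to carry out only part of a kernel. For a Borel function $\theta:K\times\mathcal X\to[0,1]$, put
$$a(y)=\int\theta(y,\cdot)\,dP_y,\qquad z(y)=\operatorname{bar}\frac{(1-\theta)P_y}{1-a(y)},\qquad 
P^\theta_y=\theta P_y+(1-a(y))\,\delta_{z(y)} .$$
The last term is omitted when $a(y)=1$. If $P$ is admissible and $\theta$ depends only on $y$, then $z=X$.

**Lemma 6.** *If $P$ is $\eta$-admissible, then so is $P^\theta$, and $m(P^\theta)\le2\iint\theta$.*

*Proof.* The barycenter is unchanged. Any nonnegative measure $\sigma\le P_y^\theta$ can be written as $\sigma_1+c\delta_z$, with $0\le\sigma_1\le\theta P_y$ and $0\le c\le1-a$. The measure
$$\sigma_1+\tfrac c{1-a}(1-\theta)P_y\le P_y\tag{7}$$
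has the same mass and barycenter as $\sigma$. Hence (3) passes to $P^\theta$. By (3), $R(y,z)\le a\eta$. Together with (4), this gives $\int R\,dP^\theta_y\le2a\eta$. ∎

**Lemma 7.** *If $P$ is $\eta$-admissible, then*
$$\int r'\,d\rho\le\eta m,\qquad \int r'^3\,d\rho\le12\int r\,(|\omega|+\eta)^2\,d\rho.$$

*Proof.* For a continuous increasing function $S$, (5) gives
$$\int S(\omega-r')\,d\rho=\int S(w)\,d\nu\ge\iint S(\omega-R).$$
Therefore $\int[S(\omega)-S(\omega-r')]\,d\rho\le\iint[S(\omega)-S(\omega-R)]$. The choice $S(s)=s$ gives the first claim. For the second, take $S(s)=s^3$ and use
$$t^3/4\le s^3-(s-t)^3\le3t(|s|+t)^2\qquad(t\ge0).\qquad∎$$

**Lemma 8 (comparison).** *Let $\psi_1,\psi_2$ be convex Lipschitz functions on $K$ with the same mean. Let $\nu_j=(\nabla\psi_j)_\#\rho$, and let $k\ge0$. If $\nu_1\ge\nu_2$ on the set $\{\psi_1^*-\psi_2^*>k\}$, then $\psi_2-\psi_1\le k$ on $K$.*

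*Proof.* Put $q=\psi_1^*-\psi_2^*$ and $\Delta=\psi_2-\psi_1$. The Fenchel inequality gives $q(\nabla\psi_1)\le\Delta\le q(\nabla\psi_2)$ almost everywhere. Thus
$$\int(q-k)_+d\nu_1\le\int(\Delta-k)_+d\rho\le\int(q-k)_+d\nu_2\le\int(q-k)_+d\nu_1 .$$
It follows that $q(\nabla\psi_1)=\Delta$ almost everywhere on $\{\Delta>k\}$. This equality says that $\nabla\psi_1(y)\in\partial\psi_2(y)$. So $(\Delta-k)_+$ has zero gradient almost everywhere and is constant. Since $\Delta$ has mean zero, the constant is zero. ∎

## 3. A duality estimate independent of ellipticity

**Lemma 9.** *Let $P$ be a kernel with $\operatorname{bar}P_y=X(y)$ almost everywhere. For every Borel set $A\subset K$,*
$$\Big|\int_A\omega\,d\rho\Big|\le\|r+r'\|_1+7\,\rho(A)^{2/3}\,\|r+r'\|_3 .$$

*Proof.* By approximation, it suffices to prove that
$$\Big|\int\chi\omega\,d\rho\Big|\le\|r+r'\|_1+7\|\chi\|_1^{2/3}\|r+r'\|_3\tag{8}$$
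for every smooth $\chi:\mathbb R^d\to[0,1]$. In Steps 1–3 we assume that $\partial K$ is smooth, and that $\phi\in C^\infty(K)$ with $D^2\phi>0$. Step 4 removes these assumptions.

*Step 1: the dual solution.* Put $g=\chi-\int\chi\,d\rho$, so that $|g|\le1$ and $\|g\|_2^2\le\|\chi\|_1$. Let $n$ be the outer unit normal of $K$. Let $\zeta\in C^\infty(K)$ solve the conormal problem
$$\xi=(D^2\phi)^{-1}\nabla\zeta,\qquad\operatorname{div}\xi=g\ \text{ in }K,\qquad\xi\cdot n=0\ \text{ on }\partial K.$$
Define the bounded function $G=\zeta\circ\nabla\phi^*$ on $\mathbb R^d$.

On $\Sigma=\nabla\phi(K)$, the map $\nabla\phi^*$ is the smooth inverse of $\nabla\phi$, and $\nabla G(X(y))=\xi(y)$.

Each point outside the interior of $\Sigma$ has a unique representation
$$x=\nabla\phi(y)+s\,n(y),\qquad y\in\partial K,\quad s\ge0,$$
and then $y=\nabla\phi^*(x)$. This is the optimality condition in the definition of $\phi^*$. The differential of this parametrization is invertible, because $\tau\cdot(D^2\phi+s\,Dn)\tau>0$ for nonzero tangent vectors $\tau$.

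Thus $\phi^*$ and $G$ are smooth up to $\partial\Sigma$ from both sides, and $n(y)$ is transversal to $\partial\Sigma$. Along each exterior ray, $\phi^*$ is affine and $G$ is constant. Since $\xi\cdot n=0$, the derivative of $G$ in the direction $n(y)$ vanishes on both sides of $\partial\Sigma$. Hence $G\in C^{1,1}_{\rm loc}(\mathbb R^d)$. Also $\phi^*\in C^{1,1}$, by strong convexity of $\phi$.

*Step 2: the contact estimate.* For $|t|\le1$, put $F=\phi^*+tG$. Let $\mathcal C$ be the closed set of points at which $F$ has a global supporting plane from below. For $p\in\operatorname{int}K$, the function $F(x)-p\cdot x$ tends to $+\infty$ as $|x|\to\infty$. Therefore
$$\operatorname{int}K\subset\nabla F(\mathcal C).$$

At a point of $\mathcal C\setminus\Sigma$, the matrix $D^2F$ is positive semidefinite and $F$ is affine along a ray. So $\det D^2F=0$ there. The set $\nabla F(\partial\Sigma)$ has measure zero. On $\Sigma$, we have $\nabla F(X(y))=y+t\xi(y)$. With $E_t=\{y:X(y)\in\mathcal C\}$, the area formula now gives
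$$1\le\int_{E_t}\det(I+tD\xi)\,d\rho .$$

At points of $E_t\cap\operatorname{int}K$, the matrix $I+tD\xi=D^2F\,D^2\phi$ has nonnegative real eigenvalues, and their sum is $d+tg$. Applying $\lambda\le e^{\lambda-1}$ to each eigenvalue gives $\det(I+tD\xi)\le e^{tg}$. Since $g$ has mean zero and $|tg|\le1$,
$$\tfrac13\,\rho(K\setminus E_t)\le\int_{K\setminus E_t}e^{tg}d\rho\le\int_K e^{tg}d\rho-1\le t^2\|\chi\|_1.\tag{9}$$

Define
$$R_G(y,x)=G(x)-G(X(y))-\xi(y)\cdot(x-X(y)),$$
$$\Theta(y)=\inf\{s\ge1:\ |R_G(y,x)|\le sR(y,x)\ \text{ for all }x\in\mathbb R^d\}.$$
The condition $y\in E_t$ says exactly that $R(y,\cdot)+tR_G(y,\cdot)\ge0$. So $\{\Theta\le s\}=E_{1/s}\cap E_{-1/s}$ for $s\ge1$. By (9), $\rho\{\Theta>s\}\le6\|\chi\|_1s^{-2}$. Consequently
$$\int(\Theta-1)^{3/2}d\rho\le9\|\chi\|_1\int_1^\infty s^{-3/2}ds=18\|\chi\|_1.\tag{10}$$

*Step 3: an exact identity.* The barycenter condition gives
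$$\iint R_G=\int G\,d\nu-\int G(X)\,d\rho.$$
Since $\nabla\psi$ pushes $\rho$ to the same measure $\nu$,
$$\int R_G(y,\nabla\psi(y))\,d\rho=\int G\,d\nu-\int G(X)\,d\rho+\int\xi\cdot\nabla\omega\,d\rho .$$
Integration by parts gives $\int\xi\cdot\nabla\omega\,d\rho=-\int g\omega\,d\rho$. This equals $-\int\chi\omega\,d\rho$, because $\omega$ has mean zero. Subtracting,
$$\int\chi\omega\,d\rho=\iint R_G-\int R_G(y,\nabla\psi(y))\,d\rho .$$
The right side is at most $\int\Theta\,(r+r')\,d\rho$ in absolute value. Hölder's inequality, (10) and $18^{2/3}<7$ prove (8).

*Step 4: approximation.* In the general case, choose smooth convex bodies $K_j\subset\operatorname{int}K$ that exhaust $\operatorname{int}K$. On $K_j$, let $\phi_j$ be a mollification of $\phi$ plus $|y|^2/j$, with mollification radius less than $\operatorname{dist}(K_j,\partial K)$. Translate $P_y$ by $\nabla\phi_j(y)-\nabla\phi(y)$. These data satisfy the assumptions of Steps 1–3, with a larger fixed set $\mathcal X$.

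We have $\nabla\phi_j\to\nabla\phi$ boundedly almost everywhere. The conjugates $\phi_j^*$, taken over $K_j$, converge locally uniformly to $\phi^*$. The targets converge weakly to $\nu$. Their potentials extend to equi-Lipschitz convex functions on $\mathbb R^d$. By compactness and uniqueness, these converge to $\psi$ uniformly on $K$, and their gradients converge almost everywhere.

Hence $\omega_j,r_j,r_j'$ converge boundedly almost everywhere to $\omega,r,r'$, and (8) passes to the limit. ∎

## 4. Exponential tails

For an admissible kernel $P$, put $T_\pm(l)=\int(\pm\omega-l)_+\,d\rho$.

**Lemma 10.** *Let $\beta\ge\eta$. Suppose that every $\eta$-admissible kernel satisfies*
$$T_\pm(\beta)\le\beta\,m.\tag{11}$$
*Then every $\eta$-admissible kernel satisfies $T_\pm(l+16\beta)\le\frac12T_\pm(l)$ for all $l\ge0$.*

*Proof.* Fix $P$ and $l$, and put $k=l+15\beta$. Let $\kappa:\mathbb R\to[0,1]$ be continuous, equal to $0$ on $(-\infty,k-\beta]$ and equal to $1$ on $[k,\infty)$.

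We compare $P$ with a kernel $\tilde P=P^\theta$, and mark the quantities belonging to $\tilde P$ with tildes. For the upper and lower tails respectively, we require
$$\theta(y,x)=\kappa\big((w-\tilde w)(X(y))\big),\tag{12+}$$
$$\theta(y,x)=\kappa\big((\tilde w-w)(x)\big).\tag{12−}$$

Each of these equations has a solution, by Schauder's theorem. Indeed, consider the convex Lipschitz functions on $K$ with gradient in $\mathcal X$ and with the same mean as $\phi$. They form a compact convex subset of $C(K)$. Given such a function $\sigma$, define $\theta_\sigma$ by (12±) with $\sigma^*-\phi^*$ in place of $\tilde w$. Map $\sigma$ to the potential of $P^{\theta_\sigma}$. Uniform convergence of $\sigma$ implies uniform convergence of $\theta_\sigma$, and hence weak convergence of almost every $P_y^{\theta_\sigma}$. So the map is continuous and has a fixed point.

By Lemma 6, (11) and Chebyshev's inequality,
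$$\tilde m\le2\iint\theta,\qquad \rho\{\pm\tilde\omega>5\beta\}\le\tilde m/4.\tag{13}$$

*Upper tail.* Here $\tilde P_y=\theta P_y+(1-\theta)\delta_{X(y)}$. The second term does not charge $\{w-\tilde w>k\}$, so $\tilde\nu\le\nu$ on that set. Lemma 8 gives $\omega\le\tilde\omega+k$. Hence, by (11) for $\tilde P$,
$$T_+(k+\beta)\le\beta\tilde m.\tag{14}$$

Suppose that $\theta>0$ at $y$ and that $\tilde\omega(y)\ge-5\beta$. Then (6) for $\tilde P$ gives
$$w(X(y))>k-\beta+\tilde\omega(y)\ge l+9\beta.$$
On the other hand, (6), Jensen's inequality and (5) give
$$\int\big(w(X)-\beta-l\big)_+d\rho\le\int(w-l)_+\,d\nu\le T_+(l).$$
Therefore $\iint\theta\le\tilde m/4+T_+(l)/(8\beta)$. By (13), $\beta\tilde m\le T_+(l)/2$. With (14), this proves the claim for $T_+$.

*Lower tail.* Now $\theta=\theta(x)$, so $\tilde\nu\ge\theta\nu$. In particular, $\tilde\nu\ge\nu$ on $\{\tilde w-w>k\}$. Lemma 8 gives $-\omega\le-\tilde\omega+k$, and hence $T_-(k+\beta)\le\beta\tilde m$.

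By (5) for $\tilde P$,
$$\int_{\{\tilde w>5\beta\}}\theta\,d\nu\le\tilde\nu\{\tilde w>5\beta\}\le\rho\{\tilde\omega>5\beta\}\le\tilde m/4 .$$
If instead $\tilde w(x)\le5\beta$ and $\theta(x)>0$, then $w(x)<-l-9\beta$. By (4) and (5), $\omega(y)\le w(x)+\beta$ for $P_y$-almost every $x$. Hence
$$\nu\{w<-l-9\beta\}\le\rho\{\omega<-l-8\beta\}\le T_-(l)/(8\beta).$$
Again $\iint\theta\le\tilde m/4+T_-(l)/(8\beta)$, and we conclude as before. ∎

**Proof of Theorem 5.** Let $\Lambda\ge1$ be the smallest number such that
$$\int r'^3\,d\rho\le\Lambda^3\eta^3m\quad\text{for all $\eta$-admissible kernels}.$$
It is finite, because $r'\le M$ and $\int r'\,d\rho\le\eta m$. We show that it is bounded by an absolute constant.

Put $\beta=14\Lambda\eta$. Since $\|r\|_3\le\eta m^{1/3}$, Lemmas 7 and 9 and Young's inequality give
$$\Big|\int_A\omega\,d\rho\Big|\le2\eta m+\beta\,\rho(A)^{2/3}m^{1/3}\le\beta m+\beta\rho(A).$$
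Taking $A=\{\pm\omega>\beta\}$ proves (11). Lemma 10 then gives
$$T_\pm(\beta+16j\beta)\le2^{-j}\beta m\qquad(j=0,1,2,\dots).\tag{15}$$
Consequently
$$\int(|\omega|-\beta)_+^2\,d\rho=2\int_\beta^\infty(T_++T_-)\,dl\le128\beta^2m .$$
Now use Lemma 7, the bound $r\le\eta$, and the inequality $(|\omega|+\eta)^2\le8\beta^2+2(|\omega|-\beta)_+^2$. We obtain
$$\int r'^3\,d\rho\le12(8+256)\,\beta^2\eta\, m\le10^6\Lambda^2\eta^3m .$$
By minimality, $\Lambda^3\le10^6\Lambda^2$. Thus $\Lambda\le10^6$.

Since $m\le1$, (15) now gives the exponential estimate.

For the uniform estimate, let $|\omega|$ attain its maximum at $y_0$, and put $s=\eta/(M+\eta)$. The function $\omega$ is $\operatorname{diam}(\mathcal X)$-Lipschitz. So $|\omega|\ge\|\omega\|_\infty-\eta$ on the set $y_0+s(K-y_0)$, which has $\rho$-measure $s^d$. The exponential estimate gives $\|\omega\|_\infty\le\eta+C\eta\log(2s^{-d})$, as required. ∎

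The same argument upgrades (2) to the maximum norm. No barycenter condition is needed for this.

**Proposition 11.** *Let $P$ be any kernel such that $P_y$ is supported in $\overline B(X(y),h)$ for almost every $y$. Then both conclusions of Theorem 5 hold with $\eta=h\operatorname{diam}K$.*

*Proof.* For this class of kernels, redefine
$$m=h^{-2}\iint|x-X(y)|^2,\qquad P^\theta_y=\theta P_y+(1-a(y))\delta_{X(y)}.$$
The class is closed under $P\mapsto P^\theta$. We have $m\le1$ and $m(P^\theta)\le\iint\theta$. Inequality (4) holds. So does (6), because $w$ is $\operatorname{diam}(K)$-Lipschitz.

By (2), $\|\omega\|_2^2\le4\eta^2m$. Since $(s-\eta)_+\le s^2/(4\eta)$, we obtain (11) with $\beta=\eta$. The proof of Lemma 10 now applies without change. It gives (15), and both conclusions follow as above. ∎

## 5. Maximum-norm estimates for the scheme

We use three classical facts about continuous convex functions on $\Omega_h$ [Gu, §1.4].

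- If $\mathrm{MA}(v_1)\ge \mathrm{MA}(v_2)$ in the interior and $v_1\le v_2$ on the boundary, then $v_1\le v_2$.
- $\mathrm{MA}(v_1+v_2)\ge \mathrm{MA}(v_1)+\mathrm{MA}(v_2)$.
- If $v=0$ on the boundary, then $|v(x)|^d\le C_dD^{d-1}\operatorname{dist}(x,\partial\Omega_h)\,\mathrm{MA}(v)(\operatorname{int}\Omega_h)$.

### 5.1 Proof of Theorem 1

We may assume that $L>0$. Take
$$K=\overline B(0,L),\qquad\mathcal X=\Omega_h,\qquad\phi(y)=\max_{x\in\Omega_h}(x\cdot y-u(x)).$$
Since $u$ is $L$-Lipschitz, $\phi^*=u$ on $\Omega_h$. Moreover, $\mu=|K|\,X_\#\rho$ in the interior of $\Omega_h$. Define
$$P_y=\sum_i\lambda_i(X(y))\,\delta_{x_i},$$
where the sum is over all nodes. Then $\operatorname{bar}P_y=X(y)$, and $|K|\,\nu_P(\{x_i\})=f_i$ at each interior node.

We check that $P$ is $2\eta$-admissible. Fix $y$, and let $F$ be the face of the mesh that contains $X=X(y)$ in its relative interior. Let $T\supset F$ be a simplex. Let $Q$ and $t$ be as in (3), and put $z=\operatorname{bar}Q$. Then $z\in F$ and $X=(1-t)z+tz'$ for some $z'\in F$. Hence $|z-X|\le th_T$.

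For small $s>0$, the point $X-s(z-X)$ lies in $F$. Since $y$ is a subgradient of $u|_{\Omega_h}$ at $X$,
$$R(y,z)=u(z)-u(X)-y\cdot(z-X)\le u(z)-u(X)+\frac{u(X-s(z-X))-u(X)}s .$$
The right side does not change when an affine function is subtracted from $u$. It is therefore at most $2|z-X|\,\eta/h_T\le2t\eta$. This proves admissibility.

Put $v=\psi_P^*$. Conjugation does not increase uniform distances, so Theorem 5 gives
$$\|v-u\|_{L^\infty(\Omega_h)}\le E:=Cd\,\eta\log(2+LD/\eta).$$
We have $\mathrm{MA}(v)=|K|\,\nu_P$. Hence $v$ and $u_h$ have the same Monge–Ampère measure in the interior of $\Omega_h$.

On $\partial\Omega_h$, convexity gives $u\le u_h\le\sum_iu(x_i)\lambda_i\le u+\eta$. By the comparison principle, $|v-u_h|\le E+\eta$ on $\Omega_h$. Thus $|u-u_h|\le2E+\eta$. ∎

**Cell weights.** The original scheme of [OP] uses $f_i=\mu(V_i)$ for disjoint sets $V_i$. Suppose that these sets, indexed by all nodes, partition $\operatorname{int}\Omega_h$, and that $V_i\subset\overline B(x_i,h)$. Take $P_y=\delta_{x_i}$ when $X(y)\in V_i$, and $P_y=\delta_{X(y)}$ when $X(y)\in\partial\Omega_h$. With Proposition 11 in place of Theorem 5, the same proof gives the error bound $CdLh\log(2+D/h)$.

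### 5.2 Proof of Corollary 2

We may assume that $\varpi(h)>0$. Put
$$L=\varpi(h)/h,\qquad\tilde u(x)=\min_{z\in\overline\Omega}\big(u(z)+L|x-z|\big).$$
The function $\tilde u$ is convex and $L$-Lipschitz. Since $|u(x)-u(z)|\le\varpi(h)+L|x-z|$, we have $u-\varpi(h)\le\tilde u\le u$.

The conjugate of $\tilde u$ is the conjugate of $u$ restricted to $\overline B(0,L)$. Therefore $\mathrm{MA}(\tilde u)(E)=|\partial u(E)\cap\overline B(0,L)|$ for Borel sets $E\subset\Omega$. Outside $S_h$, all subgradients of $u$ have norm at most $L$. Hence $\mathrm{MA}(\tilde u)\le\mu$, with equality outside $S_h$.

Let $\tilde u_h$ be the discrete solution for $\tilde u$, with weights $\tilde f_i\le f_i$. Theorem 1 with $\eta=\varpi(h)$ gives
$$\|\tilde u-\tilde u_h\|_{L^\infty(\Omega_h)}\le Cd\,\varpi(h)\log(2+D/h).$$

Let $b$ be the discrete solution with zero boundary values and weights $f_i-\tilde f_i$. These weights have total mass at most $\mu(S_h)$. They vanish at nodes farther than $2h$ from $\partial\Omega_h$.

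If $b\not\equiv0$, a vertex of its set of minimizers is a node with positive weight. So $\|b\|_\infty^d\le C_dD^{d-1}h\,\mu(S_h)$. Finally, the comparison principle gives
$$\tilde u_h+b\le u_h\le\tilde u_h+\varpi(h).\qquad∎$$

### 5.3 Sharpness

*The exponent.* Let $u=|x-x_0|^{1+\alpha}$ with $0\le\alpha\le1$, where $x_0\in\Omega_h$ is at distance at least $ch$ from every node. The convex envelope of a nodal function attains its minimum at a node. Hence every such envelope has error at least $\frac12(ch)^{1+\alpha}$.

*The logarithm.* Let $u=|x|^2/2$ on the unit disc, so that $\mu$ is Lebesgue measure. Take as nodes the origin and the points $(j/n)e^{2\pi ik/n}$, $1\le j,k\le n$. Split the resulting trapezoids by diagonals, in a way that is invariant under rotation by $2\pi/n$. Then $h\asymp1/n$ and $\eta_h(u)\asymp n^{-2}$.

Let $N$ be the gauge function of the regular polygon $\Omega_h$, and let $\Omega_h^\circ$ be its polar. We look for a solution $u_h=V\circ N$, where $V(1)=\frac12$ and $V$ has positive increasing slopes $s_j$ on the intervals $[j/n,(j+1)/n]$.

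The cells of the nodes with $N\le j/n$ fill $s_j\Omega_h^\circ$. The hat functions of these nodes sum to $n\int_{j/n}^{(j+1)/n}\mathbf 1_{\{N<t\}}\,dt$. By rotational symmetry, (1) is therefore equivalent to
$$s_j^2\,|\Omega_h^\circ|=|\Omega_h|\,n^{-2}\big((j+\tfrac12)^2+\tfrac1{12}\big),\qquad0\le j<n.$$
Since $|\Omega_h|/|\Omega_h^\circ|=\cos^2(\pi/n)$,
$$u(0)-u_h(0)=\frac{\cos(\pi/n)}{n^2}\sum_{j=0}^{n-1}\sqrt{(j+\tfrac12)^2+\tfrac1{12}}-\frac12=\frac{\log n}{24\,n^2}+O(n^{-2}).$$
So the bound in Theorem 1 is attained, up to a constant factor. These meshes are not shape regular. We do not determine whether the logarithm is needed on shape-regular meshes.

## 6. Second differences

For a nodal function $v$ and an interior node $x_i$, write $M_i(v)=|\partial v(x_i)|$. This quantity is continuous in the nodal values. The cells of all nodes tile $\mathbb R^d$ up to null sets, and the cells of interior nodes are bounded. Sums in this section run over interior nodes unless stated otherwise.

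The next lemma refines [NeZ, Proposition 4.1]. It measures the consistency error in $\ell^1$.

**Lemma 12.** *Let $a,b$ be convex nodal functions with the same boundary values. Put $\mathcal E=\sum|M_i(a)-M_i(b)|$, and let $0<\epsilon<1$. There is a set $B$ of interior nodes with $\sum_BM_i(b)\le10\,\mathcal E/\epsilon$ such that*
$$\delta_ea(x_i)\ge(1-\epsilon)\,\delta_eb(x_i)$$
*whenever $x_i\in\mathcal N_e$ and none of $x_i,\,x_i\pm he$ lies in $B$.*

*Proof. Step 1: remove the large masses.* Consider the convex nodal functions $c\ge a$ that have the given boundary values and satisfy $M_i(c)\le(1+\epsilon)M_i(b)$ at all interior nodes. They form a compact set. It is nonempty, since it contains the convex envelope of the boundary values. Choose $c$ in this set to minimize $\sum c(x_i)$, and put $B_1=\{c>a\}$.

On $B_1$ we have $M_i(c)=(1+\epsilon)M_i(b)$. Otherwise we could lower $c(x_i)$ slightly and take the convex envelope. This does not increase any other mass, so it would contradict minimality.

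At every node outside $B_1$, including the boundary nodes, $\partial a(x_i)\subset\partial c(x_i)$. Because the cells tile $\mathbb R^d$, it follows that
$$\sum_{B_1}M_i(c)\le\sum_{B_1}M_i(a),\qquad\sum M_i(c)\le\sum M_i(a).$$
Also $M_i(c)\ge\min(M_i(a),M_i(b))$ at every interior node. Hence
$$\sum_{B_1}M_i(b)\le\mathcal E/\epsilon,\qquad\sum|M_i(c)-M_i(b)|\le3\mathcal E.\tag{16}$$

*Step 2: the contact set.* Put $z=b+(c-b)/\epsilon$. At every node,
$$\epsilon\,\partial z(x_i)+(1-\epsilon)\,\partial b(x_i)\subset\partial c(x_i).$$
Let $V_i(v)=|\partial v(x_i)\cap B(0,t)|$, with $t$ large. When $V_i(b)>0$, the Brunn–Minkowski inequality gives
$$V_i(z)\le V_i(b)\Big(\frac{V_i(c)}{V_i(b)}\Big)^{1/\epsilon}\le V_i(b)\exp\frac{V_i(c)-V_i(b)}{\epsilon V_i(b)}.\tag{17}$$
At interior nodes the exponent is at most $1$, so
$$M_i(z)\le M_i(b)+2\epsilon^{-1}|M_i(c)-M_i(b)|.\tag{18}$$
This also holds if $M_i(b)=0$. In that case $M_i(c)=0$, and the inclusion above forces $M_i(z)=0$.

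At a boundary node $x_j$, let $C_j$ be the cell defined by the boundary values alone. The cells of $b,c,z$ at $x_j$ lie in $C_j$, and they coincide with $C_j$ outside a bounded set. The set $C_j$ is stable under adding outer normals, so its volume is zero or infinite.

In the first case, the three volumes $V_j$ vanish. In the second, $V_j(b)\to\infty$ as $t\to\infty$, while $V_j(c)-V_j(b)$ stays bounded, and we apply (17). In both cases
$$V_j(z)-V_j(b)\le\epsilon^{-1}\big(V_j(c)-V_j(b)\big)+o(1).$$
The sum of $V_i(v)$ over all nodes does not depend on $v$. Therefore
$$\sum\big(M_i(z)-M_i(b)\big)\ge\epsilon^{-1}\sum\big(M_i(c)-M_i(b)\big)\ge-3\mathcal E/\epsilon .$$

Let $B_2=\{M_i(z)=0\}$. The last inequality, together with (16) and (18), gives $\sum_{B_2}M_i(b)\le9\mathcal E/\epsilon$.

At interior nodes outside $B_2$, the function $\epsilon z=c-(1-\epsilon)b$ has a supporting plane. Its second differences there are nonnegative. So $B=B_1\cup B_2$ has the required properties. ∎

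**Proof of Theorem 3.** Let $\epsilon\le\frac12$. Apply Lemma 12 to the pairs $(u_h,N_hu)$ and $(N_hu,u_h)$. Each exceptional set satisfies $\sum_Bf_i\le11\,\mathcal E_h/\epsilon$. Hence, outside at most $C\mathcal E_h/(\epsilon h^d)$ nodes of $\mathcal N_e$,
$$(1-\epsilon)\,\delta_eu\le\delta_eu_h\le(1-\epsilon)^{-1}\delta_eu .$$
Since $0\le\delta_eu\le C$, it follows that
$$h^d\,\#\{x_i\in\mathcal N_e:|\delta_e(u-u_h)(x_i)|>s\}\le\frac{C\,\mathcal E_h}{\min(s,1)}\qquad(s>0).$$
The left side is also at most $\mu(\Omega)/c$. By Theorem 1, it vanishes for $s>C|\log h|$. Multiply by $ps^{p-1}$ and integrate, using the bound $\mu(\Omega)/c$ for $s<h^2$. The result is at most $C(\mathcal E_h+h^2)|\log h|^p$. ∎

## 7. Proof of Theorem 4

We apply Section 2 with $\phi=\phi_\varepsilon$. Put
$$p(y,x)=e^{(x\cdot y-\phi_\varepsilon(y)-v_\varepsilon(x))/\varepsilon},\qquad\pi_y=p(y,\cdot)\,\nu .$$
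The kernel $\pi$ has target $\nu$, and $\operatorname{bar}\pi_y=\nabla\phi_\varepsilon(y)$. We need two bounds on the gap $R$.

First, fix $x\in\mathcal X$, and let $y_0$ maximize $x\cdot y-\phi_\varepsilon(y)$ over $K$. Restrict the integral defining $v_\varepsilon(x)$ to $y_0+s(K-y_0)$, with $s=\varepsilon/(M+\varepsilon)$. This gives
$$v_\varepsilon(x)\ge\phi_\varepsilon^*(x)-\varepsilon-d\,\varepsilon\log(1+M/\varepsilon).$$
Therefore
$$R(y,x)\le C\varepsilon|\log\varepsilon|+\varepsilon\log\big(1/p(y,x)\big).\tag{19}$$

Second, let $Q$ be a probability measure with $(1-t)Q\le\pi_y$. By Jensen's inequality,
$$\phi_\varepsilon(y')-\phi_\varepsilon(y)=\varepsilon\log\int e^{x\cdot(y'-y)/\varepsilon}d\pi_y(x)\ge\varepsilon\log(1-t)+\operatorname{bar}Q\cdot(y'-y).$$
Since this holds for all $y'\in K$,
$$R(y,\operatorname{bar}Q)\le\varepsilon\log\frac1{1-t}.\tag{20}$$

Put $\delta=\varepsilon^{d+2}$, $\theta=(1-\delta)\mathbf 1_{\{p\ge\delta\}}$ and $P=\pi^\theta$. Since $\pi_y\{p<\delta\}\le\delta$, we have $\delta\le1-a(y)\le2\delta$. By (19) and (20), $R\le\eta/2$ on $\operatorname{supp}P_y$, where $\eta=C'\varepsilon|\log\varepsilon|\ge2\varepsilon$ and $C'$ is large enough.

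For $t\ge\frac12$, condition (3) follows from the convexity of $R(y,\cdot)$. For $t\le\frac12$, it follows from (7) and (20). So $P$ is $\eta$-admissible, and Theorem 5 gives
$$\|\phi_\varepsilon-\psi_P\|_\infty\le C\varepsilon|\log\varepsilon|^2.$$

Finally, $W_2(\nu_P,\nu)\le\sqrt{2\delta}\,\operatorname{diam}\mathcal X$. By (2), $\|\psi_P-\phi_0\|_2\le CM\sqrt\delta$. The function $\psi_P-\phi_0$ is $\operatorname{diam}(\mathcal X)$-Lipschitz. Restricting to a homothetic copy of $K$ of ratio $\varepsilon$ at a maximum point of its absolute value gives
$$\|\psi_P-\phi_0\|_\infty\le M\varepsilon+CM\varepsilon^{-d/2}\sqrt\delta\le CM\varepsilon.\qquad∎$$
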